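\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[left=2.8cm,right=2.8cm,top=2cm,bottom=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmin}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathbf{N}}
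\newcommand{\Qb}{\overline{\Q}}
\newcommand{\odeg}{\operatorname{\overline{deg}}}
\newcommand{\smat}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cores}{cores}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\as}{As}
\DeclareMathOperator{\AF}{AF}
\DeclareMathOperator{\HS}{HS}
\DeclareMathOperator{\frob}{Frob}

\begin{document}
\title{On Asai--Flach Euler systems without ordinarity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a Hilbert cusp form of cohomological weight over a real quadratic field $F$, and let $p$ be any prime. We show that the Asai--Flach classes of $f$, multiplied by a factor at $p$ which excludes at most finitely many local twists, extend to integral Euler systems satisfying both the vertical and the tame norm relations. The prime $p$ may be split, inert or ramified in $F$, and $f$ may have any slope at $p$, including infinite slope. For a range of finite slopes no extra factor is needed. The proof uses a finiteness theorem for Banach representations of $\GL_2(F\otimes\Q_p)$ with an infinitesimal character, and does not use a $p$-adic local Langlands correspondence.
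\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

An Euler system has to be norm-compatible in two directions. Let $T$ be a lattice in a $p$-adic representation $V$ of $G_\Q$, and let $S$ be a finite set of primes not containing $p$. By an \emph{Euler system} for $T$ we mean classes $z_{m,n}\in H^1(\Q(\mu_{mp^n}),T)$, for $n\geq0$ and $m$ squarefree and prime to $pS$, such that
\begin{align}
\cores z_{m,n+1}&=z_{m,n},\tag{V}\label{V}\\
\cores z_{m\ell,n}&=P_\ell(\sigma_\ell^{-1})\,z_{m,n}\qquad(\ell\nmid mp,\ \ell\notin S).\tag{T}\label{T}
\end{align}
Here $\sigma_\ell$ is the arithmetic Frobenius and $P_\ell(x)=\det(1-x\frob_\ell^{-1}\mid V^*(1)^{I_\ell})$. The vertical relation \eqref{V} is what makes such classes usable in Iwasawa theory \cite{Rub}.

Let $F$ be a real quadratic field and $f$ a cuspidal Hilbert newform over $F$ of weight $(k+2,k'+2)$, with $k,k'\geq0$ of the same parity. Let $\Pi$ be the finite part of its automorphic representation, and $\rho_f$ its Galois representation over a sufficiently large finite extension $E/\Q_p$ with ring of integers $\Oo$. For $0\leq j\leq\min(k,k')$ we take $V=(V_f^{\as})^*(-j)$, where $V_f^{\as}$ is the Asai representation, and we let $T\subset V$ be any stable lattice.

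Lei, Loeffler and Zerbes \cite{LLZ} constructed an Euler system for $V$ when $f$ is ordinary at $p$, with a restriction on the split primes $\ell$. Grossi \cite[Theorems 7.3.1 and 7.3.2]{Gro} removed that restriction, for ordinary $f$ which are not twists of base changes. Groutides \cite{Grou} then proved \eqref{T} in motivic cohomology at unramified primes and showed that it is integrally optimal; see also \cite{CFL}. The hypothesis at $p$ has remained. The vertical relation is obtained by inverting a $U(p)$-eigenvalue, and this is also so in \cite{LoeS} and in the families of \cite{LS}. If the eigenvalue is not a unit the denominators are unbounded, and if $\Pi_p$ is supercuspidal there is nothing to invert. For the analogous Beilinson--Flach classes, bounded Euler systems at non-ordinary primes were conjectured in \cite{BLLV}, and obtained for certain symmetric squares in \cite{BLV}.

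In this paper we remove every hypothesis at $p$. Put $\Gamma_0=\Z_p^\times$, $\Gamma_n=1+p^n\Z_p$ for $n\geq1$, and $Q_n=\smat{\Gamma_n&\Z_p\\0&1}$. Each vector $w\in\Pi_p$ fixed by $Q_n$ determines Asai--Flach classes
\[
\AF_{m,n}(w)\in H^1(\Q(\mu_{mp^n}),V)
\]
(Definition \ref{defAF}). The group $\Q_p^\times$ acts on these cohomology groups through the Artin map, and we write $\sigma_p$ for the image of $p$.

\begin{thmin}[Theorem \ref{main}]
Let $f$ and $p$ be arbitrary. There are an $\Oo$-submodule $\Pi_p^\circ$ spanning $\Pi_p$ and an ideal $\mathfrak a\subset\Oo[\Q_p^\times]$, with $\Oo[\Q_p^\times]/\mathfrak a$ a finitely generated $\Oo$-module, with the following property. For every $n\geq0$, every $Q_n$-invariant $w\in\Pi_p^\circ$ and every $a\in\mathfrak a$, there is an Euler system for $T$ such that
\[
z_{m,n}=a\cdot\AF_{m,n}(w)\qquad\text{for all }m.
\]
\end{thmin}

The module $\Pi_p^\circ$ is the integral structure coming from completed cohomology. The ideal $\mathfrak a$ does not depend on $m$, $n$ or $w$. It contains a non-zero polynomial in $\sigma_p$, which takes the place of the factor $1-p^j\sigma_p/\alpha$ of the ordinary theory, and only finitely many characters of $\Q_p^\times$ vanish on it. We allow $p=2$, reducible residual representations, CM forms and base changes. The relation \eqref{T} includes the primes $\ell\notin S$ which ramify in $F$.

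If $w$ is an eigenvector for the integrally normalised operator $U(p)$, with eigenvalue $\alpha\neq0$, the formula of the ordinary theory defines classes $z_{m,n,\alpha}$ with coefficients in $V$; see \eqref{zalpha}. For these we can often dispense with $\mathfrak a$.

\begin{thmin}[Theorem \ref{slope}]
Suppose that one of the following holds.
\begin{itemize}
\item[(a)] $p$ splits, and the two partial slopes of $w$ are less than $k+1$ and $k'+1$ respectively.
\item[(b)] $p$ does not split and $v_p(\alpha)<1+\min(k,k')$.
\item[(c)] $p$ does not split, $v_p(\alpha)=1+\min(k,k')$, and $\rho_f$ is absolutely irreducible on the decomposition group at $p$.
\end{itemize}
Then there is $C\in E^\times$ such that, for every $n\geq1$, some Euler system for $T$ satisfies $z_{m,r}=C\alpha^nz_{m,r,\alpha}$ for all $m$ and all $r\leq n$.
\end{thmin}

Suppose that $\Pi_p$ is unramified. Then a suitable $w$ exists whenever $p$ splits. In parallel weight it also exists when $p$ does not split, unless $f$ is non-ordinary and $\rho_f$ is nevertheless reducible at $p$.

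The best possible form of the first theorem would have a non-zero constant in place of $a$ in all cases. We do not prove this; see Remark \ref{short}. Nor do we prove anything about the non-vanishing of Asai--Flach classes.

\subsection*{Strategy and organisation of the paper}
Put $H=\GL_2\subset G=\operatorname{Res}_{F/\Q}\GL_2$ and $F_p=F\otimes\Q_p$. Siegel units are norm-compatible in the mirabolic tower, a point of view emphasised in \cite{LoeS}. They can therefore be paired with any $Q_n$-invariant vector in the completed cohomology of the Hilbert modular surface, and even with a vector which is invariant only modulo $p^r$. (Completed cohomology is used in the study of Kato's Euler system in \cite{CW}.) The relation \eqref{V} then becomes a local question: is a given test vector a trace, modulo $p^r$, from level $Q_r$ for every $r$?

In \S\ref{local} we prove the finiteness theorem which controls this question (Theorem \ref{finite}). The module we study is the one underlying Breuil's functor \cite{Bre}. The use of a graded module to control it goes back to \cite{BHHMS}, and the idea of extracting relations in that graded module from Casimir elements is due to Sorgdrager \cite{Sor}. We need a quantitative form of these relations, valid for all $p$, and we prove it from scratch. The new point is the contraction estimate of Proposition \ref{contract}.

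In \S\ref{towards} we deduce that the obstruction to being a trace lies in a finitely generated $\Oo$-module, and we give the zeta integral computation needed for \eqref{T}. In \S\ref{completed} we show that the $f$-part of completed cohomology satisfies the hypotheses of \S\ref{local}, adapting the method of \cite{DPS}. The classes are defined in \S\ref{classes}, and the two theorems are proved in \S\ref{ES}.

\section{Local representation theory at $p$}\label{local}

Let $\varpi$ be a uniformiser of $\Oo$ and $\FF$ the residue field, and normalise $v_p(p)=1$. Write $F_p=\Q_p[\delta]$, where $\delta^2=D$ is a squarefree integer, and put $e=v_p(D)\in\{0,1\}$. Set
\[
n(x)=\smat{1&x\\0&1},\qquad d(x)=\smat{x&0\\0&1},\qquad\varphi=d(p),\qquad N_1=n(\Z_p),
\]
and identify $\Gamma=\Gamma_0$ with $d(\Z_p^\times)$. The $N_1$-invariants of any representation of $G(\Q_p)$ are stable under $n(F_p)$, under $\Gamma$, and under the operator
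\[
\Phi=\sum_{x=0}^{p-1}n(x)\varphi,
\]
which commutes with $\Gamma$.

In this section $B$ is a unitary $E$-Banach representation of $G(\Q_p)$ with unit ball $B^\circ$, and $\bar B=B^\circ/\varpi$. We assume:
\begin{equation}\tag{$\star$}\label{star}
\parbox{0.85\textwidth}{$B$ is admissible as a representation of $\SL_2(F_p)$, and the centre of the enveloping algebra of $\mathfrak{sl}_2(F_p)$ acts by scalars on the locally analytic vectors of $B$.}
\end{equation}

\subsection{A filtration}
Let $\mathsf e,\mathsf h,\mathsf f$ be the standard basis of $\mathfrak{sl}_2(\Q_p)$, and let $\mathsf e',\mathsf h',\mathsf f'$ be their products with $\delta$. For a large integer $m_0$, to be fixed later, put
\[
\mathsf x=p^2\mathsf e',\quad\mathsf y=\mathsf e,\quad\mathsf a_1=p^{m_0}\mathsf h',\quad\mathsf a_2=p^{m_0}\mathsf h,\quad\mathsf z_1=4D^{-1}p^{2m_0-2}\mathsf f',\quad\mathsf z_2=2p^{2m_0-2}\mathsf f.
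\]
The two Casimir elements are $(\sqrt D\mathsf h\pm\mathsf h')^2+4(\sqrt D\mathsf e\pm\mathsf e')(\sqrt D\mathsf f\pm\mathsf f')$, up to linear terms. Hence there are central elements which, up to linear terms, are
\begin{equation}\label{casimir}
C_1=\mathsf a_1^2+D\mathsf a_2^2+D\mathsf x\mathsf z_1+2p^2D\,\mathsf y\mathsf z_2,\qquad
C_2=\mathsf a_1\mathsf a_2+\mathsf x\mathsf z_2+\tfrac12p^2D\,\mathsf y\mathsf z_1.
\end{equation}
The six elements span a lattice $\mathfrak g_0$ with $[\mathfrak g_0,\mathfrak g_0]\subset p^{m_0-3}\mathfrak g_0$, so $G_0=\exp\mathfrak g_0$ is a uniform open subgroup of $\SL_2(F_p)$. Put $L=p^{m_0-4}$, and assume $L\geq2p+1$. In this section $q$ always denotes a power of $p$. The commutator of a $q$-th power with any element of $G_0$ is an $Lq$-th power.

Let $X,Y,A_1,A_2,Z_1,Z_2\in\Lambda=\Oo[[G_0]]$ be $\exp(\mathsf x)-1,\dots,\exp(\mathsf z_2)-1$. Every element of $\Lambda$ is uniquely a series $\sum c_\beta b^\beta$ in the ordered monomials $b^\beta$ in these variables. With $\vartheta=(p-1)/8$ we assign weights, all lying in $[1,p)$:
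\[
\begin{array}{c|cccccc}
b&X&Y&A_1&A_2&Z_1&Z_2\\\hline
\nu(b)&1&1+\vartheta&1+(1+4e)\vartheta&1+\vartheta&1+2\vartheta&1+(2+4e)\vartheta
\end{array}
\]
For $R\geq2p$ put $\nu_R(\sum c_\beta b^\beta)=\inf_\beta(Rv_p(c_\beta)+\nu(b^\beta))$. In the expansion of a commutator $bb'-b'b$ of two variables, the coefficient of $b^\beta$ is divisible by $p$ unless some exponent is at least $L$. So this commutator has $\nu_R\geq2p>\nu(b)+\nu(b')$. Reordering monomials shows that $\nu_R$ is a ring filtration, independent of the order of the variables, with commutative graded ring. It induces a filtration $\nu$ on $\FF[[G_0]]$ whose graded ring is the polynomial ring in the six variables. In $\FF[[G_0]]$ we have, for each variable $b$ and each $\lambda$,
\begin{equation}\label{central}
\nu(b^q\lambda-\lambda b^q)\geq Lq.
\end{equation}

\begin{defi}
For $v\in\bar B$ let $\deg v=\max\{\nu(b^\beta):b^\beta v\neq0\}$, with $\deg0=-\infty$. For $v\in B$ let $\deg_Rv=\sup_\beta(\nu(b^\beta)-Rv_p(b^\beta v))$, where $v_p$ is the valuation on $B$ defined by $B^\circ$.
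\end{defi}

We have $\deg_R\lambda v\leq\deg_Rv-\nu_R(\lambda)$, and similarly for $\deg$. If $v\in B^\circ$ reduces to $\bar v$, then $\deg\bar v\leq\deg_Rv$. A vector with $\deg_Rv<\infty$ is locally analytic by Amice's theorem, and $\mathsf x$ acts on it by the series $\log(1+X)$, and likewise for the other variables. By admissibility, $\bar B$ has only finitely many vectors of degree at most a given bound. We write $\gr\bar B$ for the graded module, on which each variable $b$ lowers degrees by $\nu(b)$, and $\sigma(v)$ for the symbol of $v$.

\begin{lemma}\label{phideg}
For $v\in\bar B$ and $\gamma\in\Gamma$ we have $\deg\gamma v=\deg v$ and $\deg\varphi v\leq p\deg v+2p^2$.
\end{lemma}
\begin{proof}
Conjugation by $\gamma$ sends each variable $b$ into $b\FF[[b]]$. For $\varphi$, use the identities $X^p\varphi=\varphi X$, $Y^p\varphi=\varphi Y$, $A_i\varphi=\varphi A_i$ and $Z_i\varphi=\varphi Z_i^p$. They give $b^\beta\varphi=X^iY^{i'}\varphi b^{\beta'}$ with $i,i'<p$ and $\nu(b^{\beta'})\geq\nu(b^\beta)/p-2p$.
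\end{proof}

The next lemma is a dual form of a torsion-freeness result in \cite{Sor}.

\begin{lemma}\label{lift}
There is $R_0$ such that each $\bar v\in\bar B$ has a lift $v\in B^\circ$ with $\deg_Rv=\deg\bar v$ for all $R\geq R_0$.
\end{lemma}
\begin{proof}
The dual $\mathbf M=\Hom_\Oo(B^\circ,\Oo)$ is a $\varpi$-torsion-free right $\Lambda$-module with finitely many generators $\mu_1,\dots,\mu_g$. So the kernel of $\FF[[G_0]]^g\to\mathbf M/\varpi$ is the reduction of the kernel of $\Lambda^g\to\mathbf M$. Choose finitely many elements $r_i$ of the latter such that the symbols of the $\bar r_i$ generate the graded module of the former. For $R_0$ large we have $\nu_{R_0}(r_i)=\nu(\bar r_i)$.

Choose monomials $m_i$, of the form $\mu_lb^\beta$, whose symbols are a basis of $\gr(\mathbf M/\varpi)$. They are a topological $\Oo$-basis of $\mathbf M$. For $\nu_{R_0}$, the module $\gr\Lambda^g$ is spanned by the multiples of the symbols of the $r_i$ and the $(\gr\Oo)$-multiples of the $m_i$. By successive approximation, every monomial can be written in $\mathbf M$ as
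\[
\mu_lb^\beta=\sum_ic_im_i,\qquad R_0v_p(c_i)+\nu(m_i)\geq\nu(b^\beta).
\]
Define $v$ by letting $m_i(v)$ be a lift of $m_i(\bar v)$, with zero lifted to zero. Then $m_i(v)=0$ if $\nu(m_i)>\deg\bar v$. Therefore $R_0v_p(b^\beta v)\geq\nu(b^\beta)-\deg\bar v$ for all $\beta$, and this remains true for larger $R$.
\end{proof}

\subsection{Action of the Casimir elements}

\begin{prop}\label{relations}
There is $\kappa\in(0,1]$, independent of $m_0$, such that for all sufficiently large $q$, all $v\in\bar B$ and $i=1,2$,
\begin{align*}
\deg A_i^qv&\leq\deg v-(\nu(A_i)+\kappa)q,\\
\deg Z_i^qX^qv&\leq\deg v-(\nu(Z_i)+1+\kappa)q.
\end{align*}
\end{prop}
\begin{proof}
Take $R=\rho q$, with $\rho$ a real number close to $p-1$. In $q\log(1+b)$, the term involving $b^{qs}$, for $s\in\Z[1/p]_{>0}$, has
\[
\nu_R=q\,(s\nu(b)-\rho v_p(s)).
\]
The expression in brackets lies below any given bound for only finitely many $s$. For $\rho=p-1$ and $1<\nu(b)<p$, its minimum is $\nu(b)$ and is attained only at $s=1$. For $b=X$ it is attained at $s=1$ and at $s=p$. The leading part of $q\log(1+b)$ is therefore $b^q$ if $b\neq X$, and $X^q+p^{-1}X^{pq}$ if $b=X$. (For $p=2$ we ignore signs, which disappear on reduction.)

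Substitute these series in $q^2C_1$ and $q^2C_2$. The weights were chosen so that, for $\rho=p-1$, the terms of $C_i$ in \eqref{casimir} not involving $\mathsf y$ have equal valuation, while the term involving $\mathsf y$ has larger valuation. If we decrease $\rho$ slightly, the leading terms with the highest power of $p$ dominate. If we increase it slightly, those with the lowest power dominate. Up to a constant factor, the dominant part is $\mathsf C(X^q,A_1^q,A_2^q,Z_1^q,Z_2^q)$, where $\mathsf C$ is the following $\nu$-homogeneous polynomial:
\[
\begin{array}{c|ccc}
&C_1,\ e=0&C_1,\ e=1&C_2\\\hline
\rho<p-1&A_1^2+DA_2^2+DXZ_1&A_2^2+XZ_1&A_1A_2+XZ_2\\
\rho>p-1&X^pZ_1&A_1^2+(D/p)X^pZ_1&X^pZ_2
\end{array}
\]
Fix one such $\rho$ on each side. All the other terms coming from \eqref{casimir} have valuation larger by at least $\kappa'q$, where $\kappa'\in(0,1]$ depends only on $p$ and $D$. The linear terms of $C_i$, and the scalar by which $C_i$ acts, contribute terms with $\nu_R\geq R(v_p(q)-O(1))$. These obey the same bound once $q$ is large.

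Apply the identities \eqref{star} to a lift of $v$ as in Lemma \ref{lift}, and reduce modulo $\varpi$. For each of the four polynomials $\mathsf C$ we get
\begin{equation}\label{four}
\deg\mathsf C(X^q,A_1^q,A_2^q,Z_1^q,Z_2^q)v\leq\deg v-(\nu(\mathsf C)+\kappa')q.
\end{equation}
At a common zero over $\overline\FF_p$ of these polynomials we have $XZ_2=0$, hence $A_1A_2=0$. The polynomials coming from $C_1$ then give $XZ_1=A_1=A_2=0$, for either value of $e$. So there is a power $q'$ of $p$, depending only on $p$ and $D$, such that $A_i^{q'}$ and $(Z_iX)^{q'}$ are homogeneous combinations of the four polynomials. Substitute $q$-th powers in these identities. By \eqref{central}, reordering the factors introduces only terms whose weight is larger by at least $(L-2p)q\geq\kappa'q$. The proposition, for $qq'$ and $\kappa=\kappa'/q'$, now follows from \eqref{four}.
\end{proof}

Since $\kappa$ is independent of $m_0$, we may now fix $m_0$ so that
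\begin{equation}\label{choice}
L\geq4M/\kappa,\qquad\text{where }M=2p^8.
\end{equation}

\subsection{Action of $\Phi$}
Put $\UU=\bar B^{N_1}=\ker Y$. By Proposition \ref{relations}, $\gr\bar B$ is killed by $A_i^{q_0}$ and $(Z_iX)^{q_0}$ for some $q_0$. Hence $X^{q_0}\gr\UU$ is killed by $Y$, $A_i^{q_0}$ and $Z_i^{q_0}$. The kernel of $X$ on this module thus lies in bounded degree and is finite, so the module is Artinian over $\FF[X]$. It follows that $\Delta=X^l\gr\UU$ is $X$-divisible for some $l\geq q_0$, and
\[
\gr\UU=\Delta+(\gr\UU)[X^l].
\]
The module $\Delta$ has a basis made of finitely many chains $(\sigma_i)_{i\geq0}$ of homogeneous elements with $X\sigma_{i+1}=\sigma_i$. The lifts of $\sigma_i$ to $\UU$ form a finite non-empty set. So each chain lifts to a chain $(u_i)$ in $\UU$ with $Xu_{i+1}=u_i$ and $\sigma(u_i)=\sigma_i$.

\begin{defi}
Let $\DD\subset\UU$ be the $\FF[[X]]$-module generated by the lifted chains. It is divisible of finite corank. For $v\in\UU$ put $\odeg v=\min_{u\in\DD}\deg(v-u)$.
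\end{defi}

Choose $d_0$ larger than the degrees of the initial terms of the chains and of the elements of $\Delta[X^l]$. In degrees greater than $d_0$ we have $\gr\DD=\Delta$ and $\gr\UU=\Delta\oplus(\gr\UU)[X^l]$. Call $v\in\UU$ \emph{reduced} if $\deg v>d_0$ and $X^l\sigma(v)=0$. We shall use three facts.
\begin{itemize}
\item[(D1)] If $u\in\DD$, $d\geq\max(\deg u,d_0)$ and $i\geq0$, then $u=X^iu'$ with $u'\in\DD$ and $\deg u'\leq d+i$.
\item[(D2)] A reduced vector $v$ has $\odeg v=\deg v$. Each $v$ with $\odeg v>d_0$ is congruent modulo $\DD$ to a reduced vector.
\item[(D3)] For $q$ large, if $v$ is reduced and $\deg v\geq3pq$, then $Z_i^q\sigma(v)\neq0$ for some $i$.
\end{itemize}
The first two follow from the construction. For the third, some monomial of weight $\deg v$ does not kill $\sigma(v)$. Its exponents of $Y,X,A_1,A_2$ are bounded. If both its $Z$-exponents were less than $q$, its weight would be at most $2pq+O(1)$.

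\begin{lemma}\label{gap}
There is a constant $C_0$ such that $X^iv\in\DD$ whenever $v\in\UU$ and $(1+\kappa)i\geq\deg v+C_0$.
\end{lemma}
\begin{proof}
Fix one large $q$. We claim that
\[
\odeg X^qv\leq\max\bigl(3pq,\ \odeg v-(1+\kappa)q\bigr).
\]
We may assume that $\deg v=\odeg v=d$ and $\odeg X^qv\geq3pq$. Write $X^qv=u+v'$ with $u\in\DD$ and $v'$ reduced. Then $\deg u\leq d-q$, so $u=X^qu'$ with $\deg u'\leq d$ by (D1). Thus $v'=X^q(v-u')$. By (D3) and Proposition \ref{relations}, for some $i$,
\[
\deg v'-\nu(Z_i)q=\deg Z_i^qX^q(v-u')\leq d-(\nu(Z_i)+1+\kappa)q.
\]
This proves the claim. Iterate it until $\odeg$ is at most $3pq$. After that, $3pq+1$ further applications of $X$ send the vector into $\DD$.
\end{proof}

\begin{lemma}\label{stable}
The module $\DD$ is stable under $\Gamma$ and $\Phi$. For $q$ large, if $u\in\DD$ and $\deg u\leq Mq$, then $Z_1^qu$ and $Z_2^qu$ lie in $\DD$.
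\end{lemma}
\begin{proof}
Write $u=X^iu'$ as in (D1). By Lemma \ref{phideg}, $\gamma u$ is $X^i$ times a vector of $\UU$ of degree at most $i+O(1)$, and $\Phi u=X^{pi}\Phi u'$ with $\deg\Phi u'\leq pi+O(1)$. For $i$ large, Lemma \ref{gap} gives the first assertion.

For the second, let $Z$ be $Z_1$ or $Z_2$ and take $i=\lceil2Mq/\kappa\rceil$. Then $\deg u'\leq Mq+i<Lq$ by \eqref{choice}. So \eqref{central} gives $YZ^qu'=0$ and $Z^qu=X^iZ^qu'$. Since $(1+\kappa)i\geq2Mq+i\geq\deg Z^qu'+C_0$, Lemma \ref{gap} applies again.
\end{proof}

\begin{prop}\label{contract}
There is $d_1$ such that $\odeg\Phi^4v\leq\max(d_1,\frac34\odeg v)$ for all $v\in\UU$. In particular $\varinjlim_\Phi\UU/\DD$ is finite-dimensional.
\end{prop}
\begin{proof}
By Lemmas \ref{phideg} and \ref{stable}, we may assume that $d=\deg v=\odeg v$ is large. Choose $q$ with $p^3q\leq d<p^4q$. Then $\deg\varphi^4v\leq Mq$ and
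\[
Z_i^q\varphi^4v=\varphi^4Z_i^{p^4q}v=0.
\]
Since $\Phi^4v\in\FF[Y]\varphi^4v$ and $M<L$, it follows from \eqref{central} that $Z_i^q\Phi^4v=0$ for $i=1,2$.

Suppose that $\odeg\Phi^4v\geq3pq$. Write $\Phi^4v=u+v'$ with $u\in\DD$ and $v'$ reduced; both have degree at most $Mq$. Then $Z_i^qv'=-Z_i^qu$ lies in $\DD$ by Lemma \ref{stable}. But by (D3), for some $i$ this vector has symbol $Z_i^q\sigma(v')$, which is killed by $X^l$ and has degree at least $2pq>d_0$. So it is reduced, contradicting (D2). Hence $\odeg\Phi^4v<3pq\leq3d/p^2\leq\frac34d$.

Consequently, each element of $\UU/\DD$ is sent by all large powers of $\Phi^4$ into the finite-dimensional space $\{\odeg\leq d_1\}$. This bounds the dimension of the direct limit.
\end{proof}

\subsection{The finiteness theorem}

\begin{thm}\label{finite}
Assume \eqref{star}, and let $\UU'\subset\bar B^{N_1}$ be a subspace stable under $n(F_p)$, $\Gamma$ and $\Phi$. Then the dimension of $\varinjlim_\Phi\UU'/(\gamma-1)\UU'$ is finite, and is bounded independently of the element $\gamma\in\Gamma$ of infinite order.
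\end{thm}
\begin{proof}
Let $\DD'$ be the maximal divisible submodule of $\UU'\cap\DD$; it has finite codimension there. The divisible modules $\FF[[X]]\Phi^s\DD'$ decrease with $s$, so they stabilise at a module $\DD_1$ with $\DD_1=\FF[[X]]\Phi\DD_1$. By Proposition \ref{contract}, $\varinjlim_\Phi\UU'/\DD_1$ is finite-dimensional. So it suffices to bound $\dim\DD_1/(\gamma-1)\DD_1$. We follow the usual proof that $\gamma-1$ is invertible on the kernel of $\psi$ in an \'etale $(\varphi,\Gamma)$-module \cite{Her}.

Choose a power $\gamma'=d(1+p^su)$ of $\gamma$, with $s\geq2$ and $u\in\Z_p^\times$, which acts trivially on $\DD_1[X^2]$. As $\gamma'X\gamma'^{-1}\equiv X\bmod X^3$, the operator $\gamma'-1$ maps $\DD_1[X^r]$ into $\DD_1[X^{r-2}]$ for every $r\geq2$. For $p\nmid i$, the operator $(1+X)^{iu}\gamma'-1$ therefore induces $iuX$ on the graded pieces of this filtration, and so it is surjective on $\DD_1$. The identity
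\[
(\gamma'-1)(1+X)^i\Phi^s=(1+X)^i\Phi^s\bigl((1+X)^{iu}\gamma'-1\bigr)
\]
shows that $(1+X)^i\Phi^s\DD_1\subset(\gamma-1)\DD_1$. Since $\Phi\DD_1=\sum_{i'}(1+X)^{pi'}\Phi^s\DD_1$, we obtain
\[
(1+X)^i\Phi\DD_1\subset(\gamma-1)\DD_1\qquad(0<i<p).
\]

The linearisation $\bigoplus_{i=0}^{p-1}(1+X)^i\otimes\DD_1\to\DD_1$ of $\Phi$ is a surjection of divisible modules of the same corank. Its kernel is thus killed by some $X^{r_0}$, with $r_0$ independent of $\gamma$. Hence each element of $\DD_1[X^r]$ has the form $\sum_{i<p}(1+X)^i\Phi u_i$ with $u_i\in\DD_1[X^{\lceil(r+r_0)/p\rceil}]$. Modulo $(\gamma-1)\DD_1$ only $\Phi u_0$ survives. Iterating, we find
\[
\DD_1[X^r]\subset\Phi^{s'}\DD_1[X^{r_0+2}]+(\gamma-1)\DD_1
\]
for $s'$ large. So $\dim\DD_1/(\gamma-1)\DD_1\leq\dim\DD_1[X^{r_0+2}]$.
\end{proof}

\section{Towards norm relations}\label{towards}

\subsection{Universal traces}\label{traces}
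We keep the hypothesis \eqref{star}, and put $\MM=(B^\circ)^{N_1}$. We allow the action of $d(\Q_p^\times)$ to be twisted by a fixed continuous character with values in $\Oo^\times$. Let $n_1=1$ if $p$ is odd and $n_1=2$ if $p=2$, so that $\Gamma_n\simeq\Z_p$ for $n\geq n_1$.

\begin{defi}\label{defob}
Let
\[
\XX=\varprojlim_r\XX_r,\qquad\XX_r=\varinjlim_\Phi\,(\MM/\varpi^r)_{\Gamma_r},
\]
and let $\ob:\MM\to\XX$ be the natural map. The group $\Q_p^\times$ acts on $\XX$, with $p$ acting as $\Phi$. Let $\mathfrak a\subset\Oo[\Q_p^\times]$ be the annihilator of $\XX$.
\end{defi}

\begin{prop}\label{univ}
The $\Oo$-modules $\XX$ and $\Oo[\Q_p^\times]/\mathfrak a$ are finitely generated. Let $n\geq n_1$ and $v\in\MM^{\Gamma_n}$, with $\ob(v)=0$. Then for every $r\geq n$ there are $s_r\geq0$ and $v_r\in(\MM/\varpi^r)^{\Gamma_r}$ such that
\[
\Tr_{\Gamma_n/\Gamma_r}v_r=\Phi^{s_r}v\bmod\varpi^r.
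\]
\end{prop}
\begin{proof}
The space $\MM/\varpi$ embeds in $\bar B^{N_1}$, and the twisting character is trivial on $\Gamma_1$ modulo $\varpi$. By Theorem \ref{finite}, $\dim\XX_r/\varpi$ is bounded independently of $r$. The transition maps are surjective, so $\XX$ is finitely generated by Nakayama's lemma. Hence so is $\Oo[\Q_p^\times]/\mathfrak a\subset\operatorname{End}_\Oo\XX$.

Let $\gamma$ generate $\Gamma_n$, so that $\gamma'=\gamma^{p^{r-n}}$ generates $\Gamma_r$. As $v$ vanishes in $\XX_r$, we have $\Phi^{s_r}v=(\gamma'-1)u$ in $\MM/\varpi^r$ for some $s_r$ and $u$. Take $v_r=(\gamma-1)u$. Then $(\gamma'-1)v_r=(\gamma-1)\Phi^{s_r}v=0$, and the trace of $v_r$ is $(\gamma'-1)u$.
\end{proof}

\subsection{Zeta integrals at the tame primes}
Fix $\omega$ with $\Oo_F\otimes\hat\Z=\hat\Z\oplus\hat\Z\omega$. For any prime $\ell$ put
\[
\phi_{\ell,0}=\ch(\Z_\ell^2),\qquad\phi_{\ell,s}=\ch\bigl(\ell^s\Z_\ell\times(1+\ell^s\Z_\ell)\bigr)\ \ (s\geq1),\qquad\eta_{\ell,s}=n(\omega/\ell^s).
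\]
Let $K_1(\ell^2)\subset H(\Z_\ell)$ be the stabiliser of $\phi_{\ell,2}$, and let $W_\ell$ be its subgroup defined by $\det\equiv1\bmod\ell$. Then $W_\ell\subset\eta_{\ell,1}G(\Z_\ell)\eta_{\ell,1}^{-1}$. We normalise $\vol H(\Z_\ell)=1$.

The next lemma is a variant of the local computation in \cite[\S4]{Gro}, which follows the method of \cite{LSZ}. It treats split, inert and ramified primes together.

\begin{lemma}\label{tamelemma}
Let $\pi$ be an irreducible generic complex representation of $G(\Q_\ell)$ with a spherical vector $w_0$, and let $x\in\C^\times$. Let $\mathfrak z$ be a linear form on $\Ss(\Q_\ell^2)\otimes\pi$ with $\mathfrak z\circ h=x^{-v_\ell(\det h)}\mathfrak z$ for $h\in H(\Q_\ell)$. Then
\[
\frac{1}{\ell\vol(W_\ell)}\,\mathfrak z\bigl(\phi_{\ell,2}\otimes(1-\eta_{\ell,1})w_0\bigr)=L(\as\pi,x)^{-1}\,\mathfrak z(\phi_{\ell,0}\otimes w_0),
\]
where the Asai $L$-factor is written as a function of $x=\ell^{-s}$.
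\end{lemma}
\begin{proof}
The largest quotient of $\Ss(\Q_\ell^2)$ with a given central character is of Whittaker type \cite[Proposition 3.3]{LoeZ}. For $\pi'$ of Whittaker type, $\dim\Hom_{H(\Q_\ell)}(\pi'\otimes\pi,\C)\leq1$ \cite[Main Theorem]{LoeG}. So $\mathfrak z$ is a multiple of the value at $x$ of the zeta integral
\[
I(\phi,w)=\int_{n(\Q_\ell)\backslash H(\Q_\ell)}\mathcal W_w(h)\,\phi((0,1)h)\,x^{v_\ell(\det h)}\,dh,
\]
divided by a generator of the fractional ideal spanned by these integrals. The Whittaker model is taken for the character $a+b\omega\mapsto e_\ell(b)$, with $e_\ell$ the standard character of $\Q_\ell$. This character is unramified and trivial on $\Q_\ell$. Normalise $\mathcal W_{w_0}(1)=1$. It suffices to prove the formula for $I$.

We have $I(\phi_{\ell,0},w_0)=L(\as\pi,x)$. For $\ell$ unramified in $F$ this is the computation of \cite[\S\S2--3]{Gro}. For $\ell$ ramified and Satake parameters $\beta_1,\beta_2$, the integral is
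\[
\frac{1}{1-\beta_1^2\beta_2^2x^2}\sum_{i\geq0}\frac{\beta_1^{2i+1}-\beta_2^{2i+1}}{\beta_1-\beta_2}x^i=\frac1{(1-\beta_1^2x)(1-\beta_1\beta_2x)(1-\beta_2^2x)}.
\]
This is the right factor, since the inertia invariants of the tensor induction form the symmetric square.

The vector $w=(1-\eta_{\ell,1})w_0$ is fixed by the principal congruence subgroup of level $\ell^2$, and $\mathcal W_w(d(y))=(1-e_\ell(y/\ell))\ch(\Z_\ell^\times)(y)$. Hence $I(\phi_{\ell,2},w)=\vol(K_1(\ell^2))\frac{\ell}{\ell-1}=\ell\vol(W_\ell)$.
\end{proof}

\section{Completed cohomology of Hilbert modular surfaces}\label{completed}

\subsection{The Eisenstein part}
Fix $N\geq3$ prime to $p$, and a non-zero vector $w^p$ in the prime-to-$p$ part of $\Pi$ fixed by the principal congruence subgroup $K^p$ of level $N$. Let $Y_G(K_p)$ be the Hilbert modular surface over $\Q$ of level $K^pK_p$. The Galois group $\KK$ of this tower is the quotient of $G(\Z_p)$ by the closure of the group of units congruent to $1$ modulo $N$. It is locally isomorphic to $G^c(\Q_p)$, where $G^c$ is the quotient of $G$ by the norm-one torus in its centre. Put
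\[
\NN^i=\varprojlim_{K_p}H^i(Y_G(K_p)_{\Qb},\Oo(2)),\qquad\NN=\NN^2,\qquad\widetilde H=\Hom^{\rm cts}_\Oo(\NN,E).
\]
Let $\bar K_p$ be the image of $K_p$ modulo units, and let $M$ be a finite $\Oo[\bar K_p]$-module, with associated sheaf $\mathscr M$. By the dual form of the results of \cite{Eme}, the $\NN^i$ are finitely generated over $\Oo[[\KK]]$, and there is a spectral sequence
\begin{equation}\label{ss}
\Tor_a^{\Oo[[\bar K_p]]}(\NN^i,M)\Longrightarrow H^{i-a}(Y_G(K_p)_{\Qb},\mathscr M(2)).
\end{equation}

Let $\TT_0=\Oo[T_{\mathfrak q},S_{\mathfrak q}^{\pm1}:\mathfrak q\nmid pN]$. Its profinite completion $\TT$ acts on all these groups. Let $\theta:\TT\to\Oo$ be the eigensystem attached to $f$. Let $\mathrm{Cl}$ be the narrow ray class group of $F$ modulo $Np^\infty$, and let $\mathcal I$ be the kernel of the map
\[
\TT\to\Oo[[\mathrm{Cl}\times\mathrm{Cl}]],\qquad T_{\mathfrak q}\mapsto[\mathfrak q]_1+\mathrm{Nm}(\mathfrak q)[\mathfrak q]_2,\quad S_{\mathfrak q}\mapsto[\mathfrak q]_1[\mathfrak q]_2.
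\]

\begin{lemma}\label{eis}
There is $\tau\in\mathcal I$ with $\theta(\tau)\neq0$. It has the following properties, for all $K_p$ and $M$.
\begin{itemize}
\item[(i)] The ideal $\mathcal I$, hence $\tau$, kills $H^i(Y_G(K_p)_{\Qb},\mathscr M)$ for $i\neq2$.
\item[(ii)] $\tau$ kills the kernel and cokernel of $(\NN\otimes M)_{K_p}\to H^2(Y_G(K_p)_{\Qb},\mathscr M(2))$.
\item[(iii)] The endomorphism $\tau^2$ of $\NN$ factors through a finite free $\Oo[[\KK]]$-module.
\end{itemize}
\end{lemma}
\begin{proof}
By Chebotarev's theorem, $\TT/\mathcal I$ carries a pseudocharacter of $G_F$ which factors through $G_F^{\rm ab}$ and sends Frobenius elements to the $T_{\mathfrak q}$. As $\rho_f$ is absolutely irreducible, $\theta(\mathcal I)\neq0$.

The congruence kernel of $\SL_2/F$ is trivial \cite{Ser}, and $K^p\cap\SL_2$ has no quotient of order $p$. So a homomorphism from the fundamental group of a component to a finite abelian $p$-group factors through the determinant once $K_p$ is shrunk. The unit group has rank one, so the homomorphism vanishes when $K_p$ is shrunk further. Thus $\varinjlim_{K_p}H^1=0$ with coefficients in $M$.

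It follows that $\varinjlim H^1_c$ is a quotient of the space of functions on the cusps, while $\varinjlim H^0$ is a subspace of it. This space is parabolically induced from functions on ray class groups, so $\mathcal I$ kills it. By Hochschild--Serre, $\mathcal I$ kills $H^0$, $H^1$ and $H^1_c$ of $\mathscr M$ at every level. The ideal $\mathcal I$ is stable under transposition of Hecke operators, so it kills $H^3$ by Poincar\'e duality. Finally $H^4=0$. This proves (i).

Therefore $\tau\NN^3=0$ and $\NN^4=0$, and \eqref{ss} gives (ii). It also shows that $\Tor_1(\NN,M)$, modulo the image of $\Tor_3(\NN^3,M)$, is a subquotient of $H^1$. So $\tau^2$ kills $\Tor_1(\NN,M)$. By duality and passage to the limit, $\tau^2$ kills $\Ext^1_{\Oo[[\KK]]}(\NN,M')$ for all finitely generated $M'$. Apply this to the kernel $M'$ of a surjection from a finite free module onto $\NN$ to get (iii).
\end{proof}

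\subsection{The Banach representation attached to $f$}
We use the normalisations of \cite[\S\S5--7]{Gro}. Choose $t,t'$ with $k+2t=k'+2t'$, and put $j'=j+t+t'$. Let $\mathcal V$ be the algebraic representation of $G$ which gives the sheaf $\mathscr V=\mathcal H^{[\lambda]}$, $\lambda=(k,k',t,t')$, of \emph{loc.\ cit.} Each $w\in\Pi_p^{K_p}$, together with $w^p$, defines a Galois-equivariant map
\begin{equation}\label{proj}
H^2(Y_G(K_p)_{\Qb},\mathscr V(2-j'))\longrightarrow V.
\end{equation}
These maps are compatible with pushforward, and $\TT$ acts on the target through $\theta$.

\begin{defi}
Let $B^\circ=\Hom^{\rm cts}_{G_\Q,\TT}(\NN(-j'),T)$ and $B=B^\circ[1/p]$.
\end{defi}

This is a unitary Banach representation of $G(\Q_p)$, and \eqref{proj} gives an equivariant map $\mathcal V\otimes\Pi_p\to B$.

\begin{prop}\label{infchar}
The representation $B$ satisfies \eqref{star}.
\end{prop}
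\begin{proof}
It is a closed subrepresentation of $\widetilde H[\theta]^{\oplus4}$, hence admissible. The centre of $G(\Q_p)$ acts on $\NN$ through $\mathrm{Cl}$, which is topologically generated by the $S_{\mathfrak q}$. So $B$ has a central character, and it is admissible for $\SL_2(F_p)$.

For the infinitesimal character we use the density argument of \cite{DPS}. Call a vector of $\widetilde H$ \emph{classical cuspidal} if it is a sum of locally algebraic vectors coming from cusp forms. By Lemma \ref{eis}(ii), $\tau$ carries each locally algebraic vector to one coming from the classical $H^2$ with algebraic coefficients. The non-cuspidal part of this cohomology is an extension of two semisimple Hecke modules, coming from the boundary and from the residual spectrum \cite{Har}, and $\mathcal I$ kills both. So $\tau^3$ carries locally algebraic vectors to classical cuspidal ones.

By Lemma \ref{eis}(iii), the endomorphism $\tau^2$ of $\widetilde H$ factors through a finite sum of copies of $C(\KK,E)$. Locally algebraic functions are dense in $C^{\rm la}(\KK,E)$. Hence $\tau^5\widetilde H^{\rm la}$ lies in the closure, in $\widetilde H^{\rm la}$, of the classical cuspidal vectors. As $\theta(\tau)\neq0$, so does $\widetilde H[\theta]^{\rm la}$.

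Let $\widetilde H_{\rm c}$ be the closure of the classical cuspidal vectors in $\widetilde H$, and let $\TT_{\rm c}$ be the quotient of $\TT$ which acts faithfully on it. The Galois representations of the cusp forms define a pseudocharacter whose values generate $\TT_{\rm c}$ topologically. So $\TT_{\rm c}$ is a complete semi-local Noetherian ring; let $\mathfrak X$ be its rigid generic fibre. By \cite[Theorem 1.1]{PQ}, the Hodge--Tate--Sen polynomials of a family of pseudocharacters have coefficients in $\Oo(\mathfrak X)$. The Hodge--Tate weights of a cusp form are those prescribed by its weight \cite{Ski}. So for each Casimir element $\Omega$ there is $\zeta\in\Oo(\mathfrak X)$ whose value at each cusp form is the eigenvalue of $\Omega$ on it.

Fix a uniform open subgroup of $\KK$. Some power of the radical of $\TT_{\rm c}$ maps the dual of the unit ball of $\widetilde H_{\rm c}$ into its product with the maximal ideal of the Iwasawa algebra. That power therefore acts with norm less than $1$ on the vectors of any fixed radius of analyticity. So the action of $\TT_{\rm c}$ on $\widetilde H_{\rm c}^{\rm la}$ extends continuously to $\Oo(\mathfrak X)$. The continuous operator $\Omega-\zeta$ kills the classical cuspidal vectors, hence their closure. Thus $\Omega$ acts on $\widetilde H[\theta]^{\rm la}$ as the scalar $\zeta(\theta)$.
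\end{proof}

\section{Definition of the classes}\label{classes}

\subsection{Pairing with Siegel units}\label{pairing}
Fix $c>1$ prime to $6pN$, and let $S$ be the set of primes dividing $cN$. Let $\phi\in\Ss(\A_f^2,\Z)$ satisfy $\phi(0)=0$ and have component $\phi_{\ell,0}$ at each $\ell\mid c$. There is then a Siegel unit ${}_cg_\phi$ on the modular curve $Y_H$. It is additive in $\phi$ and equivariant away from $c$ \cite[\S7]{LSZ}.

Let $\epsilon:H(\Q_p)\to\Z_p^\times$ be the character whose sheaf on $Y_H$ is $\Z_p(1)$. With the conventions of \cite{LSZ} it is $(\det\cdot|\det|)^{-1}$. \emph{From now on the action of $H(\Q_p)$ on $B$ is twisted by $\epsilon^{-j'}$}, and $\XX$, $\ob$ and $\mathfrak a$ refer to this action. The twist does not change $\Phi$. We write $[\,\cdot\,]$ for the Artin map on $\Q_p^\times$, so that $[p]=\sigma_p$.

Fix the component $\phi_S$ at $S$, and an open subgroup $W_S$ of the $S$-part of $H(\A_f)\cap K^p$ fixing it. For $m$ squarefree and prime to $pS$, and $m'\mid m$, put
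\[
\phi^{(m)}=\phi_S\prod_{\ell\mid m}\phi_{\ell,2}\prod_{\ell\nmid mpS}\phi_{\ell,0},\qquad W^{(m)}=W_S\prod_{\ell\mid m}W_\ell\prod_{\ell\nmid mpS}H(\Z_\ell),\qquad\eta_{m'}=\prod_{\ell\mid m'}\eta_{\ell,1}.
\]

Let $J\subset H(\Q_p)$ be compact open, with $-1\notin J$ and $\det J\subset\Gamma_n$. Let $\phi\in\Ss(\Q_p^2,\Z)^J$ vanish at $0$, and let $\xi\in(B^\circ/\varpi^r)^J$. We define a class
\[
\langle\phi,\xi\rangle_J\in H^1(\Q(\mu_{mp^n}),T/\varpi^r)
\]
in three steps. Take $K_p=JK'$, where $K'\subset G(\Q_p)$ is a small open subgroup normalised by $J$. Let $M$ be $\Oo/\varpi^r$, with $J$ acting by $\epsilon^{j'}$ and $K'$ acting trivially.
\begin{itemize}
\item The sheaf $\mathscr M(-j')$ is trivial on $Y_H(W^{(m)}J)$. Translation by $\eta_{m'}$ and the determinant give a finite map $\iota_{m'}:Y_H(W^{(m)}J)\to Y_G(K_p)_{\Q(\mu_{mp^n})}$. With $\mu$ the M\"obius function, put
\[
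\Xi=\frac1m\sum_{m'\mid m}\mu(m')\,\iota_{m',*}\bigl({}_cg_{\phi^{(m)}\otimes\phi}\bigr)\in H^3\bigl(Y_G(K_p)_{\Q(\mu_{mp^n})},\mathscr M(2-j')\bigr).
\]
\item The vector $\xi$ is a map $(\NN\otimes M)_{K_p}(-j')\to T/\varpi^r$. By Lemma \ref{eis}(ii) it induces a map
\[
\xi':H^2(Y_G(K_p)_{\Qb},\mathscr M(2-j'))\to T/\varpi^r,\qquad\xi'(y)=\theta(\tau)\,\xi(\tilde y),
\]
where $\tilde y$ is any preimage of $\tau y$.
\item Approximating $\tau$, choose $\tau_0\in\TT_0$ which kills the geometric $H^3$ and has $\theta(\tau_0)\equiv\theta(\tau)\bmod\varpi^r$. The Hochschild--Serre map $\HS$ is defined on $\tau_0\Xi$, and we set
\[
\langle\phi,\xi\rangle_J=\theta(\tau)\,\xi'_*\HS(\tau_0\Xi).
\]
\end{itemize}
Two choices $\tau_0,\tau_0'$ both give $\xi'_*\HS(\tau_0\tau_0'\Xi)$, so the class is independent of $\tau_0$. It is independent of $K'$, since each step commutes with pushforward.

By Chebotarev's theorem, the closure of the image of $\TT_0$ in $\Oo[[\mathrm{Cl}\times\mathrm{Cl}]]\times\Oo$ is unchanged if finitely many primes are omitted. So $\tau_0$ can be chosen not to involve any given prime. The varieties and Siegel units have good reduction outside $mpS\operatorname{disc}(F)$. Hence the class is unramified outside these primes, for every $r$ and $J$.

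\begin{lemma}\label{formal}
Let $J'\subset J$ be open and $h\in H(\Q_p)$. For fixed $m,n$ we have
\begin{align*}
\langle\Tr_{J/J'}\phi,\xi\rangle_J&=\langle\phi,\xi\rangle_{J'}&&\text{for $\phi$ fixed by $J'$ and $\xi$ fixed by $J$},\\
\langle\phi,\Tr_{J/J'}\xi\rangle_J&=\langle\phi,\xi\rangle_{J'}&&\text{for $\phi$ fixed by $J$ and $\xi$ fixed by $J'$},\\
\langle h\phi,h\xi\rangle_{hJh^{-1}}&=[\det h]\langle\phi,\xi\rangle_J.
\end{align*}
If $\det J\subset\Gamma_{n+1}$, the class for $n$ is the corestriction of the class for $n+1$.
\end{lemma}
\begin{proof}
The first formula and the last assertion are the transitivity of pushforward. The third formula is the reciprocity law for the components of $Y_H$. For the second, note that the closure of our group of units meets $H(\Q_p)$ inside $\{\pm1\}$, so it meets $J$ trivially. For $K'$ small, the covering $Y_G(J'K')\to Y_G(JK')$ therefore has degree $[J:J']$, and its pullback to $Y_H(W^{(m)}J)$ is $Y_H(W^{(m)}J')$. So the class $\Xi$ for $J'$ is the pullback of the class for $J$. Pullback corresponds to the transfer on coinvariants of $\NN\otimes M$, which is dual to the trace on $\xi$.
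\end{proof}

For $s\geq\max(n,2)$, let $J_{n,s}\subset H(\Z_p)$ consist of the matrices which fix $\phi_{p,s}$ and have determinant in $\Gamma_n$. These groups decrease to $Q_n$, and $\phi_{p,s}$ is the trace of $\phi_{p,s+1}$ from $J_{n,s+1}$ to $J_{n,s}$. So the following class is independent of $s$.

\begin{defi}
For $\xi\in(B^\circ/\varpi^r)^{Q_n}$ put $\mathbf z_{m,n}(\xi)=\langle\phi_{p,s},\xi\rangle_{J_{n,s}}$, with $s$ large. Taking the limit over $r$ defines $\mathbf z_{m,n}(v)\in H^1(\Q(\mu_{mp^n}),T)$ for $v\in(B^\circ)^{Q_n}$.
\end{defi}

\begin{prop}\label{zprop}
For $\xi$ fixed by $Q_{n+1}$ we have $\cores\mathbf z_{m,n+1}(\xi)=\mathbf z_{m,n}(\Tr_{\Gamma_n/\Gamma_{n+1}}\xi)$. For $\xi$ fixed by $Q_n$ and $\gamma\in\Gamma$ we have
\[
\mathbf z_{m,n}(\gamma\xi)=[\gamma]\,\mathbf z_{m,n}(\xi),\qquad\mathbf z_{m,n}(\Phi\xi)=\sigma_p\,\mathbf z_{m,n}(\xi).
\]
\end{prop}
\begin{proof}
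The first two formulas are cases of Lemma \ref{formal}. For the last, put $J=J_{n,s}$, $J'=J\cap\varphi J\varphi^{-1}$ and $J''=\varphi^{-1}J'\varphi$. Then $\Phi\xi=\Tr_{J/J'}\varphi\xi$, so
\[
\langle\phi_{p,s},\Phi\xi\rangle_J=\langle\phi_{p,s},\varphi\xi\rangle_{J'}=\sigma_p\langle\varphi^{-1}\phi_{p,s},\xi\rangle_{J''}.
\]
Now $\varphi^{-1}\phi_{p,s}=\ch(p^{s+1}\Z_p\times(1+p^s\Z_p))$ is the trace of $\phi_{p,s+1}$ from $J_{n,s+1}$ to $J''$, and we apply Lemma \ref{formal} once more.
\end{proof}

\subsection{Comparison with the Asai--Flach classes}

\begin{defi}\label{defAF}
Let $w\in\Pi_p^{Q_n}$, and choose $s$ and $K_p\supset J_{n,s}$ such that $K_p$ fixes $w$. Take the \'etale Eisenstein class ${}_c\mathrm{Eis}^{k+k'-2j}$ attached to $\phi^{(m)}\otimes\phi_{p,s}$ on $Y_H(W^{(m)}J_{n,s})$. Apply the Clebsch--Gordan map, then $\frac1m\sum_{m'\mid m}\mu(m')\iota_{m',*}$, and then the projection to Galois cohomology defined by \eqref{proj}. The result is $\AF_{m,n}(w)\in H^1(\Q(\mu_{mp^n}),V)$.
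\end{defi}

These are the classes of \cite[\S\S6.2 and 7.2]{Gro}, with an arbitrary vector at $p$ and with the usual smoothing by $c$ which makes Eisenstein classes integral.

Let $e_0$ be the tautological section of the Tate module along the tower $(J_{n,s})_s$. Let $u_j\in\mathcal V$ be the image of $e_0^{\otimes(k+k'-2j)}$ under the Clebsch--Gordan map. The group $Q_0$ acts on $u_j$ through $\epsilon^{j'}$, so $u_j\otimes w\in B$ is fixed by the twisted action of $Q_n$.

\begin{prop}\label{compare}
For $w\in\Pi_p^{Q_n}$ we have $\mathbf z_{m,n}(u_j\otimes w)=\theta(\tau)^4\AF_{m,n}(w)$ in $H^1(\Q(\mu_{mp^n}),V)$.
\end{prop}
\begin{proof}
By Kings' theorem on moments \cite{Kin} (see \cite[\S9]{LSZ} for the adelic form), the Eisenstein class is congruent modulo $p^r$ to the pushforward of ${}_cg_{\phi^{(m)}\otimes\phi_{p,s'}}\otimes e_0^{\otimes(k+k'-2j)}$ from level $J_{n,s'}$, for $s'\geq\max(r,s)$. Let $\mathcal V^\circ$ be a stable lattice containing $u_j$. The pushforward of this class to the surface is the image of $\Xi$ under the map $M\to\mathcal V^\circ/\varpi^r$ sending $1$ to $u_j$. After scaling $w$, the composite of this map with \eqref{proj}, multiplied by $\theta(\tau)^2$, is the map $\xi'$ attached to $\xi=u_j\otimes w$. The last step in the definition of the pairing contributes another $\theta(\tau)^2$. Now let $r\to\infty$.
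\end{proof}

\begin{rmk}
Little is lost by using only these data at $p$. The translates of the $\phi_{p,s}$ span the Schwartz functions vanishing at $0$. So by Lemma \ref{formal}, for a Dirichlet character $\chi$, the $\chi$-parts of the $\AF_{m,n}(w)$ span those of all Asai--Flach classes with the same data away from $p$ and with $\phi_p(0)=0$.
\end{rmk}

\section{The Euler system norm relations}\label{ES}

\subsection{The general case}
Put $\Pi_p^\circ=\{w\in\Pi_p:u_j\otimes w\in2\theta(\tau)^4B^\circ\}$, and let $\mathfrak a$ be the ideal of Definition \ref{defob}. Proposition \ref{infchar} allows us to use the results of \S\ref{traces}.

\begin{prop}\label{extend}
Let $n\geq n_1$ and $v\in(B^\circ)^{Q_n}$, with $\ob(v)=0$. Then there is an Euler system for $T$ with $z_{m,n}=\mathbf z_{m,n}(v)$ for all $m$.
\end{prop}
\begin{proof}
Take $v_r$ and $s_r$ as in Proposition \ref{univ}, and fix a non-principal ultrafilter on the set of integers $r\geq n$. For $i\geq0$ put
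\begin{equation}\label{limit}
z_{m,i}=\lim_r\ \sigma_p^{-s_r}\cores^{\Q(\mu_{mp^r})}_{\Q(\mu_{mp^i})}\mathbf z_{m,r}(v_r).
\end{equation}
The terms are unramified outside a fixed finite set. Modulo a fixed power of $\varpi$ they thus lie in a finite group, so the limit along the ultrafilter exists in $H^1(\Q(\mu_{mp^i}),T)$. The relation \eqref{V} holds by construction. For $i=n$, Proposition \ref{zprop} shows that the $r$-th term is $\mathbf z_{m,n}(v)\bmod\varpi^r$. Hence $z_{m,n}=\mathbf z_{m,n}(v)$.

It remains to prove \eqref{T}. Fix $m$ and $\ell$, and put $\mathbf H=\varprojlim_iH^1(\Q(\mu_{mp^i}),T)$. This is a finitely generated Iwasawa module without $p$-torsion, whose torsion submodule is $H^0(\Q(\mu_{mp^\infty}),T)$; see \cite{PR}. The representation $V$ is semisimple, since $\rho_f$ is. So $\mathbf H$ is separated by the $\overline E$-valued linear forms on it which are eigenvectors for $\operatorname{Gal}(\Q(\mu_{mp^\infty})/\Q)$. It suffices to check \eqref{T} after applying such a form. Let $x_0$ be its eigenvalue for $\sigma_\ell$.

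We now vary the data at $\ell$. Take $\phi\in\Ss(\Q_\ell^2,\Z)$, $g\in G(\Q_\ell)$, and an open subgroup $W\subset H(\Q_\ell)\cap gG(\Z_\ell)g^{-1}$ fixing $\phi$. Carry out \S\ref{pairing} with these data in place of $(\phi_{\ell,0},1,H(\Z_\ell))$, and form the limit \eqref{limit} with the same $v_r$ and the same ultrafilter. This gives a class $z(\phi,g,W)\in\mathbf H$. Shrinking $W$ multiplies the class by the index. So
\[
\mathfrak Z\bigl(\phi\otimes\ch(gG(\Z_\ell))\bigr)=\vol(W)\,z(\phi,g,W)
\]
defines a linear map $\Ss(\Q_\ell^2)\otimes C_c(G(\Q_\ell)/G(\Z_\ell))\to\mathbf H[1/p]$.

Translating the data by $h\in H(\Q_\ell)$ changes the modular curve by an isomorphism, which acts on roots of unity by $\sigma_\ell^{v_\ell(\det h)}$. Taking the Tate twist into account, $\mathfrak Z\circ h=(\ell^{j'}\sigma_\ell)^{v_\ell(\det h)}\mathfrak Z$. The spherical Hecke algebra acts on the second factor through Hecke correspondences on the surface, hence through $\theta$. The corresponding quotient of $C_c(G(\Q_\ell)/G(\Z_\ell))$ surjects onto $\Pi_\ell$. It is generated by its Iwahori-fixed vectors, and these have the same dimension as in an unramified principal series. As $\Pi_\ell$ is an irreducible principal series, the quotient is $\Pi_\ell$.

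We may therefore apply Lemma \ref{tamelemma}, with $x=\ell^{-j'}x_0^{-1}$. By the definition of the classes,
\[
(\cores z_{m\ell,i})_i=\frac{\mathfrak Z(\phi_{\ell,2}\otimes(1-\eta_{\ell,1})w_0)}{\ell\vol(W_\ell)},\qquad(z_{m,i})_i=\mathfrak Z(\phi_{\ell,0}\otimes w_0).
\]
Finally $L(\as\Pi_\ell,\ell^{-j'}x_0^{-1})^{-1}=P_\ell(x_0^{-1})$. This is \cite[Corollary 7.2.4]{Gro} if $\ell$ is unramified in $F$. If $\ell$ is ramified, it is the same comparison of Satake parameters, for the symmetric square.
\end{proof}

\begin{thm}\label{main}
The $\Oo$-module $\Oo[\Q_p^\times]/\mathfrak a$ is finitely generated. For all $n\geq0$, all $Q_n$-invariant $w\in\Pi_p^\circ$ and all $a\in\mathfrak a$, there is an Euler system for $T$ such that $z_{m,n}=a\cdot\AF_{m,n}(w)$ in $H^1(\Q(\mu_{mp^n}),V)$ for every $m$.
\end{thm}
\begin{proof}
The first assertion is in Proposition \ref{univ}. Multiplication by $\sigma_p^{\pm1}$ preserves Euler systems, so we may assume that $a\in\Oo[\Gamma][\Phi]$. Put $n'=\max(n,n_1)$. The index $[\Gamma_n:\Gamma_{n'}]$ divides $2$ in $\Z_p$. So
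\[
v=[\Gamma_n:\Gamma_{n'}]^{-1}\theta(\tau)^{-4}\,a\cdot(u_j\otimes w)
\]
lies in $a\MM$ and is fixed by $Q_n$. In particular $\ob(v)=0$. Apply Proposition \ref{extend} at level $n'$. By Propositions \ref{zprop} and \ref{compare}, the resulting Euler system has $z_{m,n}=a\cdot\AF_{m,n}(w)$.
\end{proof}

\begin{cor}
There is a finite set $\mathcal E$ of characters of $\Q_p^\times$ with the following property. Let $\chi$ be a character of $\operatorname{Gal}(\Q(\mu_{mp^n})/\Q)$ with $\chi\circ[\,\cdot\,]\notin\mathcal E$, and let $w\in\Pi_p^{Q_n}$. Then a non-zero scalar times the $\chi$-part of $\AF_{m,n}(w)$ is the $\chi$-part of the class $z_{m,n}$ of an Euler system for $T$.
\end{cor}
\begin{proof}
Let $\mathcal E$ be the set of characters vanishing on $\mathfrak a$, which is finite by the theorem. Scale $w$ into $\Pi_p^\circ$, and choose $a\in\mathfrak a$ on which $\chi$ does not vanish.
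\end{proof}

\subsection{Finite slope}
Put $\Oo_p=\Oo_F\otimes\Z_p$ and $N_0=n(\Oo_p)$, and write elements of $F_p$ as $z=x+y\omega$. We realise $\mathcal V$ as the polynomial functions on $F_p$ of bidegree at most $(k,k')$. For $a\in\Q_p^\times$ and $b\in F_p$, the matrix $\smat{a&b\\0&1}$ sends $g(z)$ to $a^{-t-t'}g((z-b)/a)$. The vector $u_j$ is then a multiple of $y^j$, and we scale so that $u_j=y^j$.

Let $w\in\Pi_p$ be fixed by $N_0$ and $\Gamma$. Suppose that $1\otimes w$ is an eigenvector for
\[
U(p)=\sum_{b\in\Oo_p/p}n(b)\varphi,
\]
with eigenvalue $\alpha\neq0$. If $p$ splits, we ask that it be an eigenvector for the two partial operators, with eigenvalues $\alpha_1,\alpha_2$ at the primes corresponding to $k,k'$. As in \cite[\S7.2]{Gro}, put
\begin{equation}\label{zalpha}
z_{m,n,\alpha}=\begin{cases}(p^j\sigma_p/\alpha)^n\AF_{m,n}(\eta_{p,n}w)&\text{if }n\geq1,\\(1-p^j\sigma_p/\alpha)\AF_{m,0}(w)&\text{if }n=0.\end{cases}
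\end{equation}

\begin{thm}\label{slope}
Suppose that one of the following holds.
\begin{itemize}
\item[(a)] $p$ splits, $v_p(\alpha_1)<k+1$ and $v_p(\alpha_2)<k'+1$.
\item[(b)] $p$ does not split and $v_p(\alpha)<1+\min(k,k')$.
\item[(c)] $p$ does not split, $v_p(\alpha)=1+\min(k,k')$, and $\rho_f|_{G_{F_p}}$ is absolutely irreducible.
\end{itemize}
Then there is $C\in E^\times$ such that, for every $n\geq1$, some Euler system for $T$ satisfies $z_{m,r}=C\alpha^nz_{m,r,\alpha}$ for all $m$ and all $r\leq n$.
\end{thm}
\begin{proof}
Since $w$ is an eigenvector, the formula
\begin{equation}\label{iota}
\Psi\Bigl(g\bigl(\tfrac{z-b}{p^n}\bigr)\ch(b+p^n\Oo_p)\Bigr)=\alpha^{-n}\,n(b)\varphi^n(g\otimes w)\qquad(g\in\mathcal V)
\end{equation}
defines a map $\Psi$ from locally polynomial functions on $\Oo_p$ to $B$. Functions of $y$ alone are sent to $B^{N_1}$. The map is $\Gamma$-equivariant when $a\in\Gamma$ sends $g(y)$ to $a^jg(y/a)$.

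We claim that $\Psi$ extends to a $\Gamma$-equivariant map $C^{\rm la}(\Z_p,E)\to B^{N_1}$ on locally analytic functions of $y$. We use the theorem of Amice--V\'elu and Vishik \cite{Col}: a Banach-valued distribution on locally polynomial functions of degree at most $i$, with growth of order less than $i+1$, extends uniquely to a locally analytic distribution with the same growth. Since $B$ is unitary, \eqref{iota} has growth of order $v_p(\alpha)$. In case (b) we apply the theorem to polynomials in $y$ of degree at most $\min(k,k')$. In case (a) we apply it in each of the two variables of $\Oo_p=\Z_p^2$ in turn, using the partial operators, and then restrict to functions of $y$. Uniqueness gives the equivariance.

In case (c) put $i=v_p(\alpha)$. It suffices to extend $\Psi$ to the space $\mathcal P_i$ of polynomials in $y$ of degree at most $i$. Let $\widetilde B=\Hom^{\rm cts}(\NN(-j'),V)$, and define an operator on $\Hom_{N_0}(\mathcal P_i,\widetilde B)$ by
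\[
(U\lambda)(g)=\alpha^{-1}\sum_{b\in\Oo_p/p}n(b)\varphi\,\lambda\bigl(g(b+pz)\bigr).
\]
A fixed point of $U$ defines a distribution by the formula \eqref{iota}. So we must extend the fixed point $\lambda_0:g\mapsto g\otimes w$ from $\mathcal P_{i-1}$ to $\mathcal P_i$. The restriction map
\[
\Hom_{N_0}(\mathcal P_i,\widetilde B)\to\Hom_{N_0}(\mathcal P_{i-1},\widetilde B)
\]
has cokernel killed by $\tau^2$, by Lemma \ref{eis}(iii). Its kernel is $\widetilde B^{N_0}$, on which $U$ is the unit $p^i/\alpha$ times $U(p)$. So $U-1$ is bijective on the kernel of the ordinary projector $e_{\rm ord}=\lim U(p)^{n!}$ on $\widetilde B^{N_0}$.

Locally constant functions are dense in $C(\KK,E)^{N_0}$. Hence, as in the proof of Proposition \ref{infchar}, $\tau^5e_{\rm ord}\widetilde H^{N_0}$ lies in the closure of the vectors coming from nearly ordinary cusp forms. Their Galois representations are reducible on $G_{F_p}$ \cite{Hid}, so they have trace $2$ on every commutator in $G_{F_p}$. This fails for $\rho_f$. Therefore some $\tau'\in\TT$ with $\theta(\tau')\neq0$ kills $e_{\rm ord}\widetilde B^{N_0}$.

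On fixed points of $U$, the restriction map thus has kernel killed by $\tau'$ and cokernel killed by $\tau'\tau^2$. Lift $\tau'\tau^2\lambda_0$ and multiply the lift by $\tau'$. The result is independent of the lift, so it has the same equivariance under $\TT$, $G_\Q$ and $\Gamma$ as $\lambda_0$. In particular it takes values in $B$. A scalar multiple of it extends $\lambda_0$, which proves the claim.

Now put $v_n=\Psi(y^j\ch(\Gamma_n))$. For $\gamma\in\Gamma_n$ of infinite order, $\gamma-1$ is surjective and locally nilpotent on the span of the functions $y^j(\log y)^s\ch(\Gamma_n)$, $s\geq0$. The image of this span under $\ob\circ\,\Psi$, in the finite-dimensional space $\XX[1/p]$, is therefore zero. By \eqref{iota} the vectors $\alpha^nv_n$ are bounded, and the torsion of $\XX$ is finite. So there is $C'\neq0$ such that $C'\alpha^nv_n\in B^\circ$ and $\ob(C'\alpha^nv_n)=0$ for all $n$.

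Finally, $v_n$ is the trace of $v_{n+1}$, and
\[
v_n=(p^j\Phi/\alpha)^n(u_j\otimes\eta_{p,n}w)\quad(n\geq1),\qquad v_0=(1-p^j\Phi/\alpha)(u_j\otimes w).
\]
So $\mathbf z_{m,n}(v_n)=\theta(\tau)^4z_{m,n,\alpha}$ by Propositions \ref{zprop} and \ref{compare}. Apply Proposition \ref{extend} to $C'\alpha^{n+1}v_{n+1}$, and take $C=C'\alpha\,\theta(\tau)^4$.
\end{proof}

\begin{rmk}\label{short}
A non-zero constant could replace $a$ in Theorem \ref{main} if $\ob(u_j\otimes w)$ were torsion for every $N_1$-invariant $w\in\Pi_p^\circ$. We have shown this only for the vectors of Theorem \ref{slope}. In the remaining cases, for example when $\Pi_p$ is supercuspidal, we do not know whether $\mathcal E$ contains a character of finite order. Also, the Euler systems of Proposition \ref{extend} depend on choices, and we do not claim that their classes above level $p^n$ are motivic.
\end{rmk}

\end{document}
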